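\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\XC}{\mathcal{X}}
\newcommand{\mg}{\mathfrak{m}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\claim}[2]{\begin{equation}\label{#1}
  \parbox{0.87\textwidth}{\itshape #2}\end{equation}}
\newcommand{\step}[1]{\bigskip\noindent{\bfseries\itshape #1}}
\newcommand{\prf}[1]{\noindent{\itshape Proof of \eqref{#1} -}}
\newcommand{\fin}{~$\scriptstyle\blacksquare$\medskip}

\begin{document}

\title{On the connected components of moduli stacks of shtukas}
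\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split connected reductive group over a finite field. We
determine the connected components of every geometric fibre of the moduli
stacks of $G$-shtukas on a curve, for any number of legs, any bounds and any
level disjoint from the legs. They are irreducible and are indexed by a space
of adelic double cosets. If $G$ is almost simple and simply connected and the
bounds are not all zero, then every geometric fibre is irreducible.
\end{abstract}

\maketitle

Let $X$ be a smooth projective geometrically connected curve over $\Fq$, with
function field $F$ and ring of ad\`eles $\Ad$, and let $G$ be a split
connected reductive group over $\Fq$. Fix a finite subscheme $N\subset X$ and
dominant coweights $\mu_1,\dots,\mu_r$. For an $\Fq$-scheme $V$, put
$\tau=\mathrm{id}_X\times\mathrm{Frob}_V$. A shtuka over $V$ consists of legs
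$x_1,\dots,x_r:V\to X\setminus N$ and of a chain
$$\tau^*E_0=E_r\overset{\varphi_r}{\dashrightarrow}\cdots
\overset{\varphi_2}{\dashrightarrow}E_1
\overset{\varphi_1}{\dashrightarrow}E_0$$
of $G$-torsors on $X\times V$ trivialized along $N\times V$. Here $\varphi_i$
is an isomorphism away from the graph of $x_i$, respects the trivializations,
and has relative position at most $\mu_i$. We write $\Sht_N$ for the reduced
moduli stack and $\Sht_{N,x}$ for its fibre at a geometric point $x$ of
$(X\setminus N)^r$. The stack is non-empty exactly when
$\mu=\mu_1+\cdots+\mu_r$ lies in the coroot lattice
\cite[Proposition 2.16]{Va}, and we assume this throughout.

Consider the simply connected cover of $G^\der$, and let $G_\mu$ be the product
of its simple factors that have a root not orthogonal to $\mu$. The image of
$G_\mu(\Ad)$ in $G(\Ad)$ is a normal subgroup. With $K_N\subset G(\Ad)$ the
principal congruence subgroup of level $N$, set
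$$\Pi_N=G(F)\backslash G(\Ad)/G_\mu(\Ad)K_N .$$

\medskip

\noindent{\bf Theorem A.}
{\it For every geometric point $x$ of $(X\setminus N)^r$, the connected
components of $\Sht_{N,x}$ are irreducible and are in bijection with $\Pi_N$.
In particular, $\Sht_{N,x}$ is irreducible if $G$ is semisimple and simply
connected and $\mu$ is non-zero in each simple factor.}

\bigskip

This is the analogue for shtukas of Deligne's description of the components of
a Shimura variety \cite{De}. That description rests on complex uniformization.
In the same way, the components of Drinfeld modular varieties are read off
from rigid analytic uniformization \cite{Dr1}, but no uniformization of this
kind is available for general shtukas. For $\mathrm{GL}_n$ with the two legs
of Drinfeld, the cohomology has been studied by means of compactifications and
the trace formula \cite{Dr2,LL}. The local counterparts of the problem are
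solved in \cite{Vi} for affine Deligne-Lusztig varieties of split groups, and
in \cite{Gl,GLX} for local Shimura varieties. We know of no earlier
determination of the components for general $G$ and $\mu_i$, even when $x$ is
generic and $N$ is empty. Non-split groups and legs meeting the level are not
treated here.

Our starting point is the proof by Bonnaf\'e and Rouquier \cite{BR} of the
irreducibility criterion for Deligne-Lusztig varieties. They bound the
stabilizer of a component from below by the stabilizers of components of
smaller varieties through the same point, and they conclude with a Coxeter
element. Together with strong approximation, this method decides when two
shtukas with trivial modification lie in the same component. Since $\Sht_N$ is
not proper, the main difficulty is to prove that every component contains such
a shtuka. For this we use the stabilizer argument a second time, on a level
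covering, where root subgroups play the role of subwords. It produces in each
component a shtuka acted on by a torus which is of Coxeter type at some place.
We then move the leg to such a place, along a function field version of the
Serre-Tate canonical lift. Proving irreducibility by reaching the basic locus
is a familiar strategy for Shimura varieties \cite{CO,vH}. Fibres at different
points are compared by means of Xue's smoothness theorem \cite{Xu}.

\smallskip

Theorem A will be derived from a more precise statement about one leg. Let
$k=\overline{\mathbb{F}}_q$, and let $S_N\to X\setminus N$ be the stack of
shtukas $(E,\varphi)$ with one leg, bounded by $\mu$. The locus where $\varphi$
is an isomorphism is $D_N\times(X\setminus N)$, where
$$D_N=\Bun_{G,N}(\Fq)=G(F)\backslash G(\Ad)/K_N$$
(see \cite[Proposition 2.16]{Va} and \cite[Introduction]{VL}). We call its
points {\it discrete}.

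\bigskip

\noindent{\bf Theorem A'.}
{\it Assume that $G^\der$ is simply connected, and let
$x\in(X\setminus N)(k)$.
\begin{itemize}
\item[(a)] Every connected component of $S_{N,x}$ contains a discrete point.
\item[(b)] Two discrete points lie in the same component if and only if they
have the same image in $\Pi_N$.
\end{itemize}}

\bigskip

\noindent{\sc Remark 1 - }
When $G^\der$ is simply connected, the proof gives a canonical form of
Theorem A: extension of the structure group to $G/G_\mu$ induces a bijection on
the components of each geometric fibre. For instance, if $G=\mathrm{GL}_n$ and
some $\mu_i$ is not central, then the determinant identifies the components
with the isomorphism classes of rank one shtukas having the same legs and level
and the bounds $\det\mu_i$.

\bigskip

\noindent{\sc Remark 2 - }
Suppose that $G=G_\mu$. Theorem A, applied to all levels, shows that the
monodromy homomorphism $\pi_1(\Sht_{\varnothing,x})\to\prod_uG(\OC_u)$ is
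surjective. The product is over the places that lie under no leg.

\bigskip

We now fix notation and collect the facts used in the proof. For a place $u$,
we write $F_u$, $\OC_u$ and $k_u$ for the local field, its ring of integers
and its residue field, $q_u$ for $|k_u|$, and $t$ for a uniformizer. Let $T_0$
be a split maximal torus of $G$, and let $\xi_\alpha:\mathbb{G}_a\to U_\alpha$
be the root subgroups. Relative position $\mu$ refers to the double coset of
$\mu(t)$. By \cite[Proposition 2.16 and Theorem 2.20]{Va}:
\claim{model}{$\Sht_N$ is a Deligne-Mumford stack, locally of finite type.
\'Etale locally, and compatibly with the stratifications, it is the product of
$(X\setminus N)^r$ with the affine Schubert varieties
$\mathrm{Gr}^{\le\mu_i}$. Over $(X\setminus N)^r$, the map
$\Sht_N\to\Sht_\varnothing$ is a $G(\OC_N)$-torsor.}
These Schubert varieties are normal if $G^\der$ is simply connected
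\cite{Fa,PR}.

Consider a shtuka with one leg over a $k$-algebra $A$. The completion of
$X\times\Spec A$ along $u$ is a disjoint union of copies of $\Spec A[[t]]$,
permuted cyclically by $\tau$. Suppose that the leg meets at most one of them.
On that copy (on any copy, if it meets none), $\varphi^{\deg u}$ can be written
$b\sigma$ in a trivialization, where $\sigma$ fixes $t$ and acts on $A$ by the
$q_u$-th power. This is the {\it local shtuka} at $u$. It determines the
restriction of $(E,\varphi)$ to the whole completion. If $A=k$ and the leg is
not above $u$, Lang's theorem allows us to take $b=1$. We shall use the
Serre-Tate theorem in the following form:
\claim{ST}{Let $z\in S_N(k)$, let $A$ be a complete noetherian local
$k$-algebra with residue field $k$, and fix a lift of the leg to $A$.
Deformations of $z$ over $A$ are equivalent to deformations, bounded by $\mu$,
of its local shtuka at the leg.}
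This is \cite[Theorem 5.10]{AH} for the artinian quotients of $A$, and one
passes to the limit because the moduli stack is algebraic. We only use rings
$A$ that are reduced.

\step{First step: moving the legs.}
Assume that $G^\der$ is simply connected, and put $B=(X\setminus N)^r$. Let
$B_x$ be the strict henselization of $B$ at a geometric point $x$, and let
$\eta$ be a geometric generic point of $B_x$.
\claim{smooth}{Each connected component of $\Sht_N\times_BB_x$ has irreducible,
hence non-empty, fibres at $x$ and at $\eta$.}

\prf{smooth}
Let $\HC^j$ be the $j$-th direct image with compact support on $B$ of the
$\ell$-adic intersection complex of $\Sht_N$, normalized to be perverse on the
fibres. It is defined as a limit over the Harder-Narasimhan truncations. Xue's
theorem \cite[Introduction]{Xu} states that the specialization map
$\HC^j_x\to\HC^j_\eta$ is an isomorphism. (These sheaves do not change if the
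intermediate torsors are forgotten \cite[Corollary 2.21]{Va}. Xue divides by a
lattice in the centre, but each part of $\Sht_N$ where $E_0$ has a fixed degree
is open and closed in that quotient.)

The fibres have pure dimension $d=\langle2\rho,\mu\rangle$, where $2\rho$ is
the sum of the positive roots. By the support conditions on the intersection
complex, a stalk of $\HC^d$ has a basis indexed by the irreducible components
of the corresponding fibre. Over $B_x$, the sheaf $\HC^d$ is the direct sum of
the contributions of the connected components $\CC$ of $\Sht_N\times_BB_x$. So
$\CC_x$ and $\CC_\eta$ have the same number of irreducible components.

By \eqref{model}, $\CC$ is normal and flat over $B_x$. Thus $\CC_\eta$ is
non-empty, and hence so is $\CC_x$. A smooth point of $\CC_x$ then gives a
section over $B_x$. The generic fibre of $\CC$ is connected and normal and has
a rational point, so it is geometrically irreducible.\fin

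We obtain a bijection $\spe:\pi_0(\Sht_{N,x})\to\pi_0(\Sht_{N,\eta})$. It
commutes with morphisms over $B$. For any section over $B_x$, it sends the
component of its value at $x$ to the component of its value at $\eta$. Here is
a consequence for one leg.
\claim{curve}{Let $Y$ be a connected curve over $k$, \'etale over
$(X\setminus N)_k$, and let $Y\to S_N$ be a morphism over $X$. If one point of
$Y(k)$ lies in the same component of its fibre as a discrete point, then so
does every point of $Y(k)$.}
Indeed, for $y\in Y(k)$ and $\delta\in D_N$, both $Y$ and $\delta$ give sections
over the strict henselization of $Y$ at $y$. As $\spe$ is injective, $y$ lies
in the component of $\delta$ if and only if the geometric generic point of $Y$
does.

\step{Second step: reduction to Theorem A'.}
Suppose first that $G^\der$ is simply connected. The fibres are normal, so
their connected components are irreducible. By \eqref{smooth}, we may take
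$x=(x_0,\dots,x_0)$ with $x_0\in(X\setminus N)(k)$. Composing the $\varphi_i$
gives a map $\Sht_{N,x}\to S_{N,x_0}$. It is an isomorphism over the open
stratum where the relative position is $\mu$. By \eqref{model}, this stratum
and its preimage are dense. The two stacks therefore have the same components,
and Theorem A' identifies them with $\Pi_N$.

In general, choose a central extension $1\to Z\to\tG\to G\to1$ such that $Z$ is
a split torus and $\tG^\der$ is simply connected. Lift the $\mu_i$ to coweights
$\tilde\mu_i$ whose sum is in the coroot lattice. The maps
$\mathrm{Gr}^{\le\tilde\mu_i}\to\mathrm{Gr}^{\le\mu_i}$ are finite universal
homeomorphisms, and isomorphisms on the open strata. So $\Sht_{N,x}$ is
geometrically unibranch. Its connected components are irreducible, and they
correspond to those of its open stratum.

Given a point of that stratum, lift $E_0$ to a $\tG$-torsor $\widetilde E_0$
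with level structure. Such lifts form a torsor under $\Bun_{Z,N}$. The
$\varphi_i$ lift uniquely to modifications of types $\tilde\mu_i$, and the
resulting $\widetilde E_r$ differs from $\tau^*\widetilde E_0$ by an object of
$\Bun_{Z,N}$. This object has degree zero because $\sum\tilde\mu_i$ is in the
coroot lattice. By Lang's theorem, the open stratum for $\tG$ is thus a torsor
under $\Bun_{Z,N}(\Fq)$ over the open stratum for $G$. The bijection
constructed above for $\tG$ is equivariant for this action. So
$\pi_0(\Sht_{N,x})$ is the quotient by $Z(\Ad)$ of the double coset space of
$\tG$. This quotient is $\Pi_N$, by Hilbert's Theorem 90.

It remains to prove Theorem A'. From now on, $G^\der$ is simply connected. In
particular, $G_\mu$ is a closed normal subgroup of $G$, and $\mu$ is a
cocharacter of $G_\mu$.

\step{Third step: the components through discrete points.}
Let $u$ be the place under $x$, and consider the affine Deligne-Lusztig variety
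$$\XC=\{h\in G(k((t)))/G(k[[t]])~|~h^{-1}\sigma(h)
\text{ has relative position}\le\mu\}.$$
For $g\in G(\Ad)$, let $E_g$ be the corresponding discrete point. Modify it by
$h$ at $x$, and by the Frobenius transforms of $h$ at the other points above
$u$. This defines a morphism $\Theta_g:\XC\to S_{N,x}$ such that
$\Theta_g(h)=E_{gh}$ for $h\in G(F_u)$.

Let $H\subset G(F_u)$ be the stabilizer of the connected component of $\XC$
through the base point. It contains $G(\OC_u)$. Let $\theta$ be the highest root
of a simple factor of $G_\mu$. The coroot $\theta^\vee$ is the smallest
non-zero dominant element in the coroot lattice of that factor, so
$\theta^\vee\le\mu$. For $h=\xi_\theta(c/t)$ with $c\in k$, the element
$h^{-1}\sigma(h)=\xi_\theta((c^{q_u}-c)/t)$ has relative position $\theta^\vee$
or $0$. These $h$ therefore form a line in $\XC$ through the base point. The
group $\xi_\theta(k_ut^{-1})$ stabilizes this line, so it is contained in $H$.
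These groups and $G_\mu(\OC_u)$ generate $G_\mu(F_u)$. Hence $E_g$ and $E_{gh}$
lie in the same component for all $g\in G(\Ad)$ and $h\in G_\mu(F_u)$.

Strong approximation \cite{Pr} gives
$$G_\mu(\Ad)=G_\mu(F)\cdot G_\mu(F_u)\cdot(G_\mu(\Ad)\cap gK_Ng^{-1})$$
for every $g$. Since $G_\mu(\Ad)$ and $G_\mu(F_u)$ are normal in $G(\Ad)$, this
proves the ``if'' part of (b).

For the converse, put $Q=G/G_\mu$. The image of $\mu$ in $Q$ is zero, so
$S_{N,x}$ maps to the discrete stack $\Bun_{Q,N}(\Fq)$. The map $G\to Q$ is
surjective on points over any field, by the Bruhat decomposition and Hilbert's
Theorem 90. It is also surjective on integral points and on principal
congruence subgroups, by smoothness and Lang's theorem. So the set of
isomorphism classes in $\Bun_{Q,N}(\Fq)$ is $\Pi_N$. This proves (b), and it
will also give Remark 1 once (a) is known.

We record one more fact.
\claim{basic}{Let $y\in S_{N,x}(k)$ have local shtuka $b\sigma$ at its leg. If
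$b$ is $\sigma$-conjugate to $1$ in $G(k((t)))$, then the component of $y$
contains a discrete point.}
Indeed, modifying $y$ above $u$ by an element that conjugates $b$ to $1$ gives
a discrete point. So $y$ is in the image of some $\Theta_g$. By a theorem of
Viehmann \cite{Vi}, $G(F_u)$ acts transitively on $\pi_0(\XC)$. Thus every
component of $\XC$ meets $G(F_u)/G(\OC_u)$.

\step{Fourth step: ordinary points and their tori.}
We turn to (a). The map $S_{N,x}\to S_{\varnothing,x}$ is finite \'etale, and
the preimage of the discrete locus is the discrete locus. So we may assume that
$N=\varnothing$ and $\mu\neq0$. We write $S=S_\varnothing$, and we now denote
by $v$ the place under $x$.

Call a point of $S_x(k)$ {\it ordinary} if its local shtuka at $v$ is
isomorphic to $\mu(t)\sigma$. The following fact is standard, and we recall the
argument.
\claim{ordinary}{There is a dense open substack of $S_x$ whose $k$-points are
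all ordinary.}

\prf{ordinary}
Let $M$ be the centralizer of $\mu$. Let $U_+$ and $U_-$ be generated by the
$U_\alpha$ with $\langle\alpha,\mu\rangle>0$ and $\langle\alpha,\mu\rangle<0$
respectively. \'Etale locally on the open stratum, we can write
$b=h_1\mu(t)h_2$ with $h_1,h_2$ integral. Consider the condition that the
reduction of $h_2\sigma(h_1)$ modulo $t$ lies in the big cell $U_+MU_-$. Other
choices multiply this reduction by $MU_+$ on the left and by $MU_-$ on the
right, so the condition defines an open substack. It is dense: by \eqref{ST},
a point with $b=\mu(t)h$ deforms to $\mu(t)h\gamma$, where $\gamma$ is the
tautological point of $G$ over its completed local ring at $1$.

At a $k$-point of this substack, $b$ is $\sigma$-conjugate under $G(k[[t]])$
to $g_+g_0g_-\mu(t)$, with $g_\pm\in U_\pm(k[[t]])$ and $g_0\in M(k[[t]])$. If
$g_-\equiv1\bmod t^j$, then $\mu(t)^{-1}g_-\mu(t)\equiv1\bmod t^{j+1}$. Moving
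this factor from the right to the left by a $\sigma$-conjugation gives an
expression of the same form with $g_-\equiv1\bmod t^{j+1}$. The process
converges, so we may assume that $g_-=1$. Moving $g_+$ repeatedly from the left
to the right removes it in the same way. Finally, Lang's theorem for $M$
removes $g_0$.\fin

Let $z=(E,\varphi)$ be ordinary and defined over $\mathbb{F}_{q^n}$. We attach
a torus to it by the usual Frobenius centralizer construction. Let $\GC$ be the
group scheme of automorphisms of $E$. The map
$\Phi:a\mapsto\varphi\,\tau^*(a)\,\varphi^{-1}$ is a semilinear automorphism of
its generic fibre. It fixes
$$\pi=\varphi\circ\tau^*\varphi\circ\cdots\circ\tau^{(n-1)*}\varphi
\in\GC(F\otimes\mathbb{F}_{q^n}),$$
and $\Phi^n$ is conjugation by $\pi$. Multiplying $n$ by a power of the
characteristic $p$ raises $\pi$ to that power, so we may assume that $\pi$ is
semisimple. Its centralizer is then a connected reductive group of maximal
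rank, since $G^\der$ is simply connected. On this centralizer $\Phi^n$ is
trivial, so $\Phi$ is a descent datum to $F$. Choose a maximal $F$-torus $T$ of
the descended group. Then $\pi\in T(F)$, and we have an embedding
$$\iota:T_{F\otimes k}\longrightarrow\GC_{F\otimes k}$$
onto a maximal torus which commutes with Frobenius. Let $T'\subset T$ be the
maximal torus of the normal subgroup that corresponds to $G_\mu$.

For $u\neq v$, a trivialization of $(E,\varphi)$ on the completion along $u$
makes $T_{F_u}$ a maximal torus of $G_{F_u}$, with $\pi\in G(\OC_u)$. At $v$, we
choose a trivialization in which the local shtuka is $\mu(t)\sigma$. The
$\sigma$-centralizer of $\mu(t)$ is $M(F_v)$, and $T(F_v)$ is Zariski dense in
$T$. So $T_{F_v}$ becomes a maximal torus of $M_{F_v}$. As $\mu$ is central in
$M$, it defines a cocharacter $\lambda$ of $T'$, rational over $F_v$.
\claim{sum}{The Galois conjugates of $\lambda$ over $F$ are all geometrically
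conjugate to $\mu$, and their sum is zero.}

\prf{sum}
The Galois action on $T$ is induced by semilinear automorphisms of the generic
fibre of the $G$-torsor $E$. Since $G$ is split, these preserve the conjugacy
class of a cocharacter.

The sum is Galois invariant. It is therefore enough to check that
$\langle\chi,\lambda\rangle=0$ for every $F$-rational character $\chi$ of $T$.
The element $\chi(\pi)\in F^\times$ is a unit at each $u\neq v$. At $v$, put
$j=n/\deg v$. The $\mathbb{F}_{q^n}$-structure of $E$ is given there by
$h\sigma^j$ for some $h\in G(k[[t]])$, and $(\mu(t)\sigma)^j=\pi h\sigma^j$.
So $\lambda(t)^{-j}\pi$ lies in a compact subgroup of $T(F_v)$, and $\chi(\pi)$
has valuation $j\langle\chi,\lambda\rangle$ at $v$. The product formula shows
that this valuation is zero.\fin

\step{Fifth step: a curve through an ordinary point.}
We keep $z$, $T$ and $\lambda$, and we move the leg of $z$ by twisting with
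rank one shtukas. Let $F'\subset F_v$ be the field of definition of $\lambda$,
and let $f:X'\to X$ be the corresponding covering. The inclusion in $F_v$ gives
a place $v'$ with $F'_{v'}=F_v$. Let $x'\in X'(k)$ be the point above $v'$ and
$x$. The norm of $\lambda$ is a homomorphism
$$\nu:\mathrm{Res}_{F'/F}\Gm\longrightarrow T'.$$
Over $F_v$, its restriction to the factor $\Gm$ indexed by $v'$ is $\lambda$.

Choose a finite set $\Sigma$ of at least two places, containing $v$, outside
which $f$ is \'etale, $T$ extends to a torus, and $\iota$ extends to a closed
immersion into $\GC$. Let $\mg$ be an effective divisor on $X'$ whose support
is $f^{-1}(\Sigma)\setminus\{v'\}$. Let $\RC$ be the smooth affine group scheme
over $X$ whose sections are the units on $X'$ congruent to $1$ modulo $\mg$.

If the multiplicities of $\mg$ are large enough, $\iota\nu$ extends to a
homomorphism $\RC_k\to\GC$ over $X_k$. By \cite[1.7]{BT}, it suffices to check
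that it maps $k[[t]]$-points to $k[[t]]$-points at each point above $\Sigma$.
For deep congruence subgroups, this holds by continuity. The factor $\Gm$
indexed by $v'$ acts at $x$ through $\mu$, hence integrally. It acts integrally
at the other points above $v$ as well, because $\varphi$ is an isomorphism
there. We fix such an $\mg$.

Let $J$ be the identity component of the Picard scheme over $\Fq$ of line
bundles on $X'$ trivialized along $\mg$. In the connected component of $X'_k$
containing $x'$, let $Y_0$ be the open set formed by $x'$ and the points not
above $\Sigma$. Pull back the Lang isogeny of $J$ along the map $Y_0\to J$,
$y\mapsto\OC(x'-y)$, and let $Y$ be the connected component of $(x',\OC)$ in
this covering. The curve $Y$ is \'etale over $X_k$. It has points above every
place of $F'$ outside $f^{-1}(\Sigma)$.

Write $y:Y\to X'$ for the projection, and $\Gamma$ for graphs. On $X'\times Y$
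we have a line bundle $\LC$ trivialized along $\mg$, and an isomorphism
$$\psi:\tau^*\LC\overset{\sim}{\longrightarrow}\LC(\Gamma_{x'}-\Gamma_y)$$
compatible with the trivializations. Regard $\LC$ as an $\RC$-torsor on
$X\times Y$, and put
$$E'=\LC\times^{\RC}E,\qquad\varphi'=\psi\times\varphi .$$
This makes sense because $\iota\nu$ commutes with Frobenius. In local
trivializations of $\LC$, we have $\varphi'=\iota\nu(\psi)\circ\varphi$.
\claim{family}{The pair $(E',\varphi')$ is a shtuka with the single leg
$f\circ y$, bounded by $\mu$. It defines a morphism $Y\to S$ over $X$ whose
image contains $z$.}

\prf{family}
A priori there are two legs, $x$ and $f\circ y$. The assertion about the legs
and the bound is a closed condition on $Y$, so we check it at the geometric
generic point. Near $x$, the map $\varphi$ is an isomorphism followed by
$\mu(t)$. Since $\psi$ has a simple pole at $x'$, the element $\iota\nu(\psi)$
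is the product of an integral element and $\mu(t)^{-1}$. Thus $\varphi'$ is an
isomorphism at $x$.

Near $f(y)$, the map $\varphi$ is an isomorphism, and $\psi$ has a simple zero
at $y$. Up to an integral element, $\iota\nu(\psi)$ is the value of a Galois
conjugate of $\lambda$ on a local parameter. By \eqref{sum}, the relative
position is $\mu$. Finally, $(\LC,\psi)$ is trivial at the point $(x',\OC)$,
which therefore maps to $z$.\fin

Let $u\notin\Sigma$, and trivialize $z$ on the completion along $u$. Then $T$
is a maximal torus of $G$ over $\OC_u$. On this completion, $(E',\varphi')$ is
induced from $(\LC,\psi)$ through $\nu$. In particular:
\claim{toral}{At a point of $Y(k)$ above $u\notin\Sigma$, the local shtuka is
$b\sigma$ with $b\in T'(k((t)))$.}

Suppose moreover that $u$ splits completely in the splitting field of $T$. We
can then choose the trivialization so that $T=T_0$ over $\OC_u$. The
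homomorphism $\nu$ becomes a product of cocharacters $\lambda_{u'}$ of $T_0$,
indexed by the places $u'$ of $F'$ above $u$. These are the Galois conjugates
of $\lambda$. The completed local ring of $Y$ at a point above $u'$ is
$k[[\zeta]]$, where $\zeta$ is the image of $t$. Above $u$, the only zero or
pole of $\psi$ is the simple zero $t=\zeta$ on the factor indexed by $u'$.
Units can be removed by Lang's theorem and Hensel's lemma. Hence:
\claim{split}{Over $k[[\zeta]]$, the local shtuka is
$\lambda_{u'}(t-\zeta)\sigma$, in a trivialization compatible with its
reduction to $T_0$.}

\step{Sixth step: the stabilizer of a component in a level covering.}
Let $C$ be the component of $S_x$ containing $z$. Let $u\notin\Sigma$ split
completely in the splitting field of $T$, with $q_u\ge4$. There are infinitely
many such places. Let $S'$ be the stack $S_N$ for $N=u$. It is a
$G(k_u)$-torsor over the part of $S$ lying above $X\setminus u$.
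\claim{stab}{The group $G_\mu(k_u)$ stabilizes every component of $S'_x$ above
$C$.}

\prf{stab}
Let $\Omega$ be an algebraic closure of $k(Y)$, and let $z_\Omega\in S(\Omega)$
be the generic member of the family \eqref{family}. Choose a level structure
$s$ on $z_\Omega$ that comes from its reduction to $T_0$ along $u$. Let
$H\subset G(k_u)$ be the stabilizer of the component of $S'_\Omega$ containing
$(z_\Omega,s)$. It is unchanged if $\Omega$ is enlarged.

By \eqref{smooth}, $H$ is also the stabilizer of a component of $S'_x$ above
$C$. These components are permuted transitively by $G(k_u)$, in which
$G_\mu(k_u)$ is normal. So it suffices to prove that $H\supset G_\mu(k_u)$.

Fix a place $u'$ above $u$, and a root $\alpha$ with
$\langle\alpha,\lambda_{u'}\rangle=-m<0$. We claim that
$H\supset U_\alpha(k_u)$. Take a point of $Y$ above $u'$, with completed local
ring $k[[\zeta]]$, and embed $\Omega$ over $k(Y)$ in an algebraic closure
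$\Omega'$ of $k((\zeta))$. Over $A=k[[\zeta,a]]$, consider the local shtuka
$$\lambda_{u'}(t-\zeta)\,\xi_\alpha(a)\,\sigma .$$
By \eqref{ST} and \eqref{split}, it comes from a morphism $\Spec A\to S$ which
agrees with our family on $a=0$. Over an $A[1/\zeta]$-algebra, a level
structure at $u$ is a point $g$ of $G$ such that
$$\lambda_{u'}(-\zeta)\,\xi_\alpha(a)\,\sigma(g)=g .$$
The level structure $s$ is a point of $T_0(\Omega')$ which solves this equation
for $a=0$. For $g=\xi_\alpha(c)s$, the equation becomes
$$a=(-\zeta)^mc-c^{q_u}.$$

Let $A'$ be the union of the rings $O[[c]][1/\zeta]$, where $O$ runs over the
rings of integers of the finite extensions of $k((\zeta))$ in $\Omega'$. It is
an integral $\Omega'$-algebra. The formula for $a$ defines a homomorphism
$A\to A'$. Together with the level structure $\xi_\alpha(c)s$, it gives a
morphism
$$\Spec A'\longrightarrow S'_{\Omega'}$$
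with connected source. The $q_u$ distinct roots of $c^{q_u}=(-\zeta)^mc$ have
positive valuation, so they define $\Omega'$-points of $\Spec A'$. Their images
are $q_u$ distinct level structures on $z_\Omega$, all in
$s\,U_\alpha(\Omega')$. They are therefore the level structures $sh$ with
$h\in U_\alpha(k_u)$. This proves the claim.

By \eqref{sum}, we have $\sum_{u'}\lambda_{u'}=0$. So a root that is positive
on one $\lambda_{u'}$ is negative on another. Fixing $u'$, we deduce that $H$
contains $U_\alpha(k_u)$ whenever $\langle\alpha,\lambda_{u'}\rangle\neq0$. The
subgroup generated by these groups is normalized by the other root subgroups,
so it is normal in $G_\mu(k_u)$. It meets each simple factor in a non-central
subgroup. Since $q_u\ge4$, these factors are quasi-simple, and so
$H\supset G_\mu(k_u)$.\fin

\step{Last step: a Coxeter torus.}
Let $C$ be any component of $S_x$. By \eqref{ordinary}, it has a dense open
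substack $C^\circ$ of finite type whose $k$-points are ordinary. Apply the
preceding steps to one of these points, and choose $u$ as in \eqref{stab}. Let
$T_c$ be a maximal torus of $G_\mu$ over $k_u$ whose type is a Coxeter element.
We take $q_u$ so large that some $g\in T_c(k_u)$ is killed by no root of
$G_\mu$. This is possible because the proportion of $T_c(k_u)$ killed by a root
is $O(q_u^{-1})$.

Let $C'$ be a component of the preimage of $C^\circ$ in $S'_x$. By
\eqref{stab}, it is stable under $g$. Choose a finite field over which it is
defined, and twist it by $g$. The twist is geometrically irreducible. By the
Lang-Weil estimates, and since finite \'etale gerbes over finite fields are
neutral, it has points over all extensions of large degree. Take this degree
congruent to $1$ modulo the order of $g$. We obtain a point
$z_1\in C^\circ(\mathbb{F}_{q^n})$, for some $n$, whose Frobenius acts on the
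level structures at $u$ through a conjugate of $g$.

Apply the fourth and fifth steps to $z_1$. They give $\pi_1$, $T'_1$,
$\Sigma_1$ and a curve $Y_1$. The reduction of $\pi_1\in G(\OC_u)$ is conjugate
to $g^{\pm p^j}$ for some $j\ge0$. This element is still killed by no root of
$G_\mu$, because $g$ has order prime to $p$. So the connected centralizer of
$\pi_1$ in $G_\mu$ is a maximal torus over $\OC_u$, lifting a conjugate of
$T_c$. Its generic fibre is $T'_{1,F_u}$, since the latter is a maximal torus
of $G_\mu$ that commutes with $\pi_1$.

Thus $T'_1$ is unramified at $u$, and the Frobenius element at $u$ acts on its
cocharacters as a Coxeter element. In particular, it fixes no non-zero
cocharacter. By Chebotarev's theorem, the same holds at some place
$w\notin\Sigma_1$.

Let $y_1\in Y_1(k)$ lie above $w$. By \eqref{toral}, its local shtuka is
$b\sigma$ with $b\in T'_1(k((t)))$. The Newton point of $b$ is an
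$F_w$-rational element of $X_*(T'_1)\otimes\mathbb{Q}$, so it is zero. In a
simply connected semisimple group, a $\sigma$-conjugacy class with trivial
Newton point is trivial \cite{Ko}. Hence $b$ is $\sigma$-conjugate to $1$ in
$G_\mu(k((t)))$.

By \eqref{basic}, the component of $y_1$ in its fibre contains a discrete
point. By \eqref{curve}, so does the component of $z_1$, which is $C$. This
proves (a), and completes the proofs of Theorems A' and A.

\begin{thebibliography}{GLX}

\bibitem[AH]{AH} E.~Arasteh Rad and U.~Hartl,
{\em Local $\mathbb{P}$-shtukas and their relation to global
$\mathfrak{G}$-shtukas}, M\"unster J. Math. {\bf 7} (2014), 623--670.

\bibitem[BR]{BR} C.~Bonnaf\'e and R.~Rouquier,
{\em On the irreducibility of Deligne-Lusztig varieties},
C. R. Math. Acad. Sci. Paris {\bf 343} (2006), 37--39.

\bibitem[BT]{BT} F.~Bruhat and J.~Tits,
{\em Groupes r\'eductifs sur un corps local II},
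Publ. Math. IH\'ES {\bf 60} (1984), 5--184.

\bibitem[CO]{CO} C.-L.~Chai and F.~Oort,
{\em Monodromy and irreducibility of leaves},
Ann. of Math. {\bf 173} (2011), 1359--1396.

\bibitem[De]{De} P.~Deligne,
{\em Travaux de Shimura}, S\'eminaire Bourbaki, expos\'e 389 (1971).

\bibitem[Dr1]{Dr1} V.~Drinfeld,
{\em Elliptic modules}, Math. USSR Sbornik {\bf 23} (1974), 561--592.

\bibitem[Dr2]{Dr2} V.~Drinfeld,
{\em Cohomology of compactified manifolds of modules of $F$-sheaves of
rank $2$}, J. Soviet Math. {\bf 46} (1989), 1789--1821.

\bibitem[Fa]{Fa} G.~Faltings,
{\em Algebraic loop groups and moduli spaces of bundles},
J. Eur. Math. Soc. {\bf 5} (2003), 41--68.

\bibitem[Gl]{Gl} I.~Gleason,
{\em On the geometric connected components of moduli spaces of $p$-adic
shtukas and local Shimura varieties}, {\tt arXiv:2107.03579}.

\bibitem[GLX]{GLX} I.~Gleason, D.~G.~Lim and Y.~Xu,
{\em The connected components of affine Deligne-Lusztig varieties},
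{\tt arXiv:2208.07195}.

\bibitem[vH]{vH} P.~van Hoften,
{\em Mod $p$ points on Shimura varieties of parahoric level},
Forum Math. Pi {\bf 12} (2024).

\bibitem[Ko]{Ko} R.~Kottwitz,
{\em $B(G)$ for all local and global fields}, {\tt arXiv:1401.5728}.

\bibitem[LL]{LL} L.~Lafforgue,
{\em Chtoucas de Drinfeld et correspondance de Langlands},
Invent. Math. {\bf 147} (2002), 1--241.

\bibitem[VL]{VL} V.~Lafforgue,
{\em Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands
globale}, J. Amer. Math. Soc. {\bf 31} (2018), 719--891.

\bibitem[PR]{PR} G.~Pappas and M.~Rapoport,
{\em Twisted loop groups and their affine flag varieties},
Adv. Math. {\bf 219} (2008), 118--198.

\bibitem[Pr]{Pr} G.~Prasad,
{\em Strong approximation for semi-simple groups over function fields},
Ann. of Math. {\bf 105} (1977), 553--572.

\bibitem[Va]{Va} Y.~Varshavsky,
{\em Moduli spaces of principal $F$-bundles},
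Selecta Math. {\bf 10} (2004), 131--166.

\bibitem[Vi]{Vi} E.~Viehmann,
{\em Connected components of closed affine Deligne-Lusztig varieties},
Math. Ann. {\bf 340} (2008), 315--333.

\bibitem[Xu]{Xu} C.~Xue,
{\em Smoothness of cohomology sheaves of stacks of shtukas},
{\tt arXiv:2012.12833}.

\end{thebibliography}

\end{document}
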